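\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cx}{\mathbb C}
\newcommand{\reals}{\mathbb R}
\newcommand{\integers}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\chat}{\widehat{\cx}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\nopagebreak\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}
\title{The Bers density conjecture for arbitrary Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the Bers density conjecture holds in the algebraic topology for every hyperbolic Riemann surface. In the norm topology it fails whenever the thick part has arbitrarily large components, and it holds whenever all geometric limits at infinity have finite area.
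\end{abstract}

\section{Introduction}

This paper is about Kleinian groups that preserve a simply connected domain and need not be finitely generated. Let $X=\HH/G$ be a hyperbolic Riemann surface, where $G$ is a torsion free Fuchsian group. The Banach space $P(X)$ of bounded holomorphic quadratic differentials on $X$ has two natural subsets:
\begin{itemize}
\item The set $U(X)$ of Schwarzian derivatives of univalent maps $f:\HH\to\chat$ that conjugate $G$ to a Kleinian group.
\item The {\em Bers slice} $B_X\subset U(X)$, where $f$ is also required to extend to a quasiconformal conjugacy of the sphere. The Kleinian group is then {\em quasi-fuchsian}.
\end{itemize}

\begin{conj}[Bers \cite{Bers}]\label{conj}
$B_X$ is dense in $U(X)$.
\end{conj}

There are two topologies to consider. One is the norm topology. The other is locally uniform convergence on $\HH$, which we call the {\em algebraic topology} because it gives convergence of the Kleinian groups element by element. The two agree when $X$ has finite area.

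In finite area the conjecture is a theorem. For closed $X$ and groups without parabolics, Minsky \cite{Minsky} treated bounded geometry and Bromberg \cite{Bromberg} treated unbounded geometry. The general case follows from the ending lamination theorem of Brock, Canary and Minsky \cite{BCM}. Density has also been proved for all finitely generated Kleinian groups \cite{BB,NS,Ohshika2}. In infinite area the results known to us are negative and concern the norm. Gehring \cite{Gehring} disproved the conjecture for the disk, where Thurston \cite{Thurston} later found isolated points of $U(X)$. Counterexamples were then given by Sugawa \cite{Sugawa} for groups of the second kind and by Matsuzaki \cite{Matsuzaki} for certain infinitely generated groups. More recently Matsuda \cite{Matsuda1,Matsuda2} found degenerations on the boundary of $B_X$ that have no analogue in finite type.

Our first result removes every finiteness hypothesis from the density theorem for Bers slices.

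\medskip\noindent
{\bf Theorem \ref{algebraic}} {\em For every hyperbolic Riemann surface $X$, the Bers slice $B_X$ is dense in $U(X)$ in the algebraic topology.}

\medskip
Thus a torsion free Kleinian group that preserves a simply connected hyperbolic domain $\Omega$ is an algebraic limit of quasi-fuchsian groups in the Bers slice of the quotient of $\Omega$.

In the norm topology the answer depends on the geometry of $X$. The {\em $\epsilon$-thick part} is the set where the injectivity radius is at least $\epsilon$. Note that $B_X$ is contained in the universal Teichm\"uller space $B_\HH$.

\medskip\noindent
{\bf Theorem \ref{fails}} {\em For each $\epsilon>0$ there is a $\delta>0$ with the following property. If the areas of the components of the $\epsilon$-thick part of $X$ have no finite upper bound, then some point of $U(X)$ has distance at least $\delta$ from $B_\HH$.}

\medskip
This covers, for instance, every infinite cover of a closed surface. One might now expect norm density to characterize finite area, but it does not. A {\em limit at infinity} of $X$ is a geometric limit of pointed surfaces $(X,p_n)$, where $p_n$ leaves every compact set and has injectivity radius bounded below.

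\medskip\noindent
{\bf Theorem \ref{holds}} {\em If every limit at infinity of $X$ has finite area, then $B_X$ is dense in $U(X)$ in norm.}

\medskip
Any surface built from infinitely many pairs of pants with cuff lengths tending to zero is an example. We know of no earlier example of infinite area. Together the last two theorems decide the norm conjecture for a large class of surfaces (Corollary \ref{dichotomy}). In particular, {\em if the lengths of the closed geodesics of $X$ are bounded below, then norm density holds if and only if $X$ has finite area.} We do not obtain a criterion for all surfaces. The case left open is that in which, for every $\epsilon$, the $\epsilon$-thick components have bounded area, and yet some limit at infinity has infinite area.

Here is an outline of the proofs.

The finite area theorem approximates a given group over a large subsurface $W$, but with no bound on the dilatation. When the approximation is extended to all of $G$, the translates of $W$ could undo it. We prevent this with a Poincar\'e inequality for the hyperbolic plane cut along separated geodesics. It shows that the two sides of a quasi-fuchsian group stay close together wherever the Beltrami coefficient vanishes, however large the dilatation is on the other side of the cuts. This gives Theorem \ref{algebraic}.

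The same inequality lets us draw a prescribed plane curve with the image of a long geodesic in $X$. We draw a hairpin whose two strands interlock, so that no nearby univalent map can separate them. The idea of trapping one strand with another comes from Gehring's spirals and Thurston's zippers. What is needed here is a way to do it equivariantly on any surface.

For Theorem \ref{holds} we cut $X$ along short geodesics, approximate on each piece, and choose the complex moduli of the collars so that the approximations fit together.

\section{Preliminaries}

\subsection{Bers slices}
Let $\HH^*$ be the lower half plane and $Y=\HH^*/G$ the mirror image of $X$. The mirror image of a subset $A$ is $A^*$. For a quadratic differential put $|\phi|_h(z)=(\im z)^2|\phi(z)|$. The norm on $P(X)$ is the supremum of this function. A map $f$ is {\em equivariant} if $f\circ\gamma=\rho(\gamma)\circ f$ for a representation $\rho:G\to PSL_2\cx$, its {\em holonomy}. We write $Sf$ for the Schwarzian derivative. Univalent maps satisfy Nehari's bound $\|Sf\|\le 3/2$, and $U(X)$ is compact in the algebraic topology.

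Beltrami coefficients always have norm less than $1$. Given a coefficient $\mu$ on $Y$, lift it to $\HH^*$, extend it by zero, and let $w^\mu$ be a quasiconformal homeomorphism of $\chat$ with this coefficient. Then $B_X$ consists of the differentials $\beta(\mu)=S(w^\mu|_\HH)$.

We will sometimes alter a quasiconformal map on countably many disjoint sectors, keeping the boundary values and a uniform bound on the dilatation. The result is quasiconformal, since it is a limit of maps altered on finitely many sectors.

\begin{lemma}\label{schwarz}
Let $w_1,w_2$ be quasiconformal homeomorphisms of $\chat$ that are conformal on the hyperbolic disk of radius $1/2$ about $z\in\HH$. If the coefficient $\nu$ of $w_2\circ w_1^{-1}$ has norm at most $k$, then $|Sw_1-Sw_2|_h(z)=O(k)$.
\end{lemma}

\pf Replace $\nu$ by $t\nu/k$ with $|t|<1$. The resulting Schwarzian at $z$ is holomorphic in $t$ and is bounded by Nehari's bound on the disk. Apply the Schwarz lemma. \qed

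\subsection{Collars}
Let $c$ be a simple closed geodesic of length $\ell\le1$, represented by $\gamma(z)=e^\ell z$. Put
$$\zeta=(\log z)/\ell,\qquad y=\im\zeta,\qquad m=\pi/\ell .$$
Then $\gamma$ is $\zeta\mapsto\zeta+1$, the half planes $\HH$ and $\HH^*$ are $0<y<m$ and $-m<y<0$, and $c$ lifts to $y=m/2$. The {\em height} of a point is $\min(|y|,m-|y|)$. At a cusp we choose $\zeta$ so that the parabolic is $\zeta\mapsto\zeta+1$, and the height is $|y|$. By the collar lemma, the points of height at least $1$ form disjoint embedded collars and cusp neighborhoods in $X$ and in $Y$.

Let $f$ be an equivariant map that is either univalent on $\HH$ or a quasiconformal homeomorphism of $\chat$. If $\rho(\gamma)$ is loxodromic, normalize it to be an expansion fixing $0$ and $\infty$, and put
$$\lambda=\log f(\gamma z)-\log f(z),\qquad \xi=(\log f)/\lambda .$$
If it is parabolic, normalize it to be $z\mapsto z+1$ and put $\lambda=0$, $\xi=f$. We call $\xi$ the {\em flat coordinate}. It satisfies $\xi(\zeta+1)=\xi(\zeta)+1$. For a homeomorphism of the sphere, $\xi$ is defined on the whole $\zeta$-plane and
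\begin{equation}\label{period}
\xi(\zeta+2im)=\xi(\zeta)+2\pi i/\lambda .
\end{equation}

\begin{lemma}\label{collar}
\begin{enumerate}
\item Let $\xi$ be holomorphic and injective on a horizontal band, with $\xi(\zeta+1)=\xi(\zeta)+1$. For some constant $\kappa$, the function $\xi-\zeta-\kappa$ and its first three derivatives are $O(e^{-2\pi r})$ at distance $r\ge1$ from the edges.
\item Let $\phi=Sf\in U(X)$ and put $\alpha(\phi)=\lambda/\ell$. Then $|\alpha(\phi)-1|\le1$, and at height $r\ge1$ in the collar
$$\left|\phi-\tfrac12(1-\alpha(\phi)^2)\,\ell^2d\zeta^2\right|_h=O(r^2e^{-2\pi r}).$$
In a cusp, $|\phi|_h=O(r^2e^{-2\pi r})$.
\end{enumerate}
\end{lemma}

\pf The Koebe theorem gives $|\xi'|\le8$ at distance $1/2$ or more from the edges. Since $\xi'$ is periodic with mean $1$, part 1 follows from its Fourier series.

The annulus $\HH/\langle\gamma\rangle$, of modulus $m$, embeds in the torus $\cx/(\integers+2\pi i\lambda^{-1}\integers)$ when $\lambda\ne0$. So $\im(2\pi i/\lambda)\ge m$, which says $|\alpha(\phi)-1|\le1$. By the chain rule for the Schwarzian, $\phi=\left(\frac12\ell^2-\frac12\lambda^2\xi'^2+S\xi\right)d\zeta^2$. Now use part 1 and $|d\zeta^2|_h\le r^2$. A cusp is the case $\ell=\lambda=0$. \qed

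Note that $|\ell^2d\zeta^2|_h\le1$, with equality on $c$.

\subsection{Surfaces of finite area}

\begin{lemma}\label{converge}
Suppose the Fuchsian groups $G_n$ converge geometrically to a lattice $G$. Let $\mu_n$ be $G_n$-invariant coefficients on $\HH^*$ that converge almost everywhere to a $G$-invariant coefficient $\nu$. Assume there is a $k<1$ such that, on each compact subset of $\HH^*$, $|\mu_n|\le k$ for large $n$. Then, suitably normalized, $w^{\mu_n}\to w^\nu$ locally uniformly on $\HH\cup\HH^*$.
\end{lemma}

\pf Normalize the maps at a point of $\HH$. Along a subsequence they converge on $\HH$ to a univalent $G$-equivariant map $f$, whose holonomy group $\Gamma$ is discrete and isomorphic to $G$. On $\HH^*$ the maps omit a fixed disk, so we may assume they converge to an equivariant map $v$. This is either constant or a quasiconformal embedding with coefficient $\nu$. It is not constant, because $\Gamma$ has no global fixed point.

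So $f(\HH)$ and $v(\HH^*)$ are disjoint, simply connected, invariant domains with quotients of finite type. Each is a whole component of the domain of discontinuity, since its complement in that component is a discrete set. A finitely generated Kleinian group with two invariant components is quasi-fuchsian \cite{Maskit}. Uniqueness in simultaneous uniformization now identifies $f$ and $v$ with $w^\nu$. \qed

We need the finite area density theorem together with convergence of spherical area.

\begin{theorem}\label{finite}
Let $X$ have finite area and let $Sf\in U(X)$. There are equivariant quasiconformal homeomorphisms $w_n$ of $\chat$, conformal on $\HH$, such that $w_n\to f$ locally uniformly on $\HH$ and $\area w_n(A)\to\area f(A)$ for every measurable $A\subset\HH$.
\end{theorem}

\pf We recall the standard choice of approximants (see \cite{Ohshika1,Brock2}) and observe that it gives the last assertion. Let $\Gamma$ be the holonomy group. By tameness \cite{Bonahon}, its end invariants consist of $X$, a multicurve of accidental parabolics, and for each complementary subsurface $R$ either a conformal structure $Y_R$ of finite type or a filling ending lamination. The ending lamination theorem \cite{BCM} says that these determine $\Gamma$ as a marked group, up to conjugacy.

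Choose marked surfaces $Y_n$ on which the length of the multicurve tends to zero and the subsurfaces of the first type converge to the $Y_R$. In each subsurface of the second type, require a curve of length at most $1$ that converges projectively to a measure on the ending lamination. Let $w_n$ give the quasi-fuchsian group with conformal boundary $X$ and $Y_n$, and pass to a subsequence that converges on $\HH$.

Lengths in the quotient 3-manifold are at most twice the lengths on $Y_n$ \cite{Bers}. So the multicurve is parabolic in the limit. By continuity of the length function \cite{Brock1}, the chosen laminations have length zero in the limit, and so they are its ending laminations. As in Lemma \ref{converge}, the Riemann maps of $w_n(\HH^*)$, based over a subsurface $R$ of the first type, converge to the Riemann map of a component with quotient $Y_R$. Thus the limit has the end invariants of $\Gamma$, and we may normalize so that $w_n\to f$.

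This also shows that each point of the domain of discontinuity of $\Gamma$ outside $f(\HH)$ lies in $w_n(\HH^*)$ for large $n$. The limit set of $\Gamma$ has area zero \cite{Bonahon,Canary}. Therefore $\limsup\area w_n(\HH)\le\area f(\HH)$. The spherical Jacobians converge pointwise on $\HH$, so they converge in $L^1$. \qed

\subsection{A Poincar\'e inequality}

\begin{lemma}\label{poincare}
Let $0<d\le1$, and cut $\HH^*$ along a family of geodesic segments or complete geodesics that are pairwise at least $2d$ apart. Let $V$ be a resulting component, with its boundary. If $u:V\to\reals^n$ is continuous, has finite Dirichlet integral, and tends to zero at the circle at infinity, then in the hyperbolic metric
$$\int_V|u|^2\,dA+\int_{\partial V}|u|^2\,ds\le C(d)\int_V|\nabla u|^2\,dA .$$
\end{lemma}

\pf In the coordinate $x+iy$, the form $\omega_0=dx/y$ has norm $1$ and $d\omega_0=dA$. Along any geodesic $\omega_0=d\vartheta$, where $|\vartheta|\le\pi$ and $|d\vartheta|\le1$. Indeed, on a semicircle $\vartheta$ is the angle, up to sign. For each cut, extend $\vartheta$ by orthogonal projection to its geodesic. Let $\chi$ be a cutoff equal to $1$ near the cut and supported in its $d$-neighborhood. Then
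$$\omega=\omega_0-\sum d(\chi\vartheta)$$
is bounded in terms of $d$, vanishes along $\partial V$, and has $d\omega=dA$. For real $u$ of compact support, Stokes' theorem gives
$$\int_Vu^2\,dA=-2\int_Vu\,du\wedge\omega\le C\|u\|_2\|\nabla u\|_2 .$$
In general, apply this to $\max(|u|-t,0)$ and let $t\to0$. The boundary term is bounded by $C\int_V(|u|^2+|\nabla u|^2)$, by integrating across the collars of width $d$. \qed

\section{Algebraic limits}

In this section $G$ contains a hyperbolic element unless we say otherwise. The {\em border} of $X$ is the quotient of the intervals of discontinuity of $G$. Call a closed connected subsurface $W\subset X$ {\em admissible} if:
\begin{itemize}
\item its fundamental group $G_W$ is finitely generated and contains a hyperbolic element;
\item its frontier is a finite union of disjoint simple geodesics, each either closed or with both ends on the border, and all these endpoints are distinct.
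\end{itemize}
Let $\tilde W$ be the convex lift of $W$ preserved by $G_W$.

\begin{lemma}\label{exhaust}
There is a universal $d>0$ such that every compact subset of $\HH$ lies in $\tilde W$ for some admissible $W$ with this property: the geodesics bounding any one component of $\HH-G\tilde W$ are pairwise at least $2d$ apart.
\end{lemma}

\pf Exhaust the union of $X$ and its border by compact subsurfaces and straighten their frontiers. The lifts are convex and their ideal boundaries become dense in the circle, so they exhaust $\HH$. This gives an admissible $W_0$ whose lift contains the compact set. Fix disjoint horodisks at the endpoints of its frontier, and measure an infinite frontier geodesic by its length between its two horodisks. Among admissible subsurfaces that contain $W_0$ and have the same endpoints, choose $W$ with total frontier length within $1$ of the infimum.

Suppose two geodesics $g_1,g_2$ bounding a complementary component $V$ are less than $2d$ apart. They are not asymptotic, so they have a common perpendicular. If $d$ is small, the segments of length $4$ centered at its feet bound a strip whose points are within $1/10$ of both geodesics. No point of $V$ is within $1/10$ of three boundary geodesics. So the strip lies in $V$, and an element of $G$ that moved it to meet itself would preserve $\{g_1,g_2\}$. Such an element fixes a point and is trivial. Thus the strip embeds in $X$. Attaching it to $W$ and straightening shortens the frontier by more than $7$, a contradiction. \qed

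Let $G_0$ be a finitely generated Fuchsian group of the second kind containing a hyperbolic element. For each of its intervals of discontinuity, use a coordinate in which the interval is the positive real axis. For $0<\eta<\pi/2$ let $\HH_\eta$ be $\HH$ with all the crescents $0<\arg z\le\eta$ removed.

\begin{lemma}\label{cap}
Let $f$ be univalent on $\HH$ and $G_0$-equivariant. There are $G_0$-equivariant quasiconformal homeomorphisms $w_n$ of $\chat$, conformal on $\HH_\eta$, such that $w_n\to f$ locally uniformly on $\HH_\eta$ and $\area w_n(A)\to\area f(A)$ for every measurable $A\subset\HH_\eta$.
\end{lemma}

\pf Let $\Gamma$ be the holonomy group. Each crescent has an infinite cyclic stabilizer, whose holonomy consists of similarities in a suitable coordinate. In the image of the open crescent choose an invariant smooth curve. Place small disjoint round disks along it, invariantly and evenly spaced. Bridge each gap by the disk whose diameter is the shortest segment across the gap. This gives an invariant chain of round disks in which neighbors are tangent and other pairs are disjoint. Do this $\Gamma$-equivariantly for all the crescents, and let $V$ be the part of $f(\HH)$ on the $f(\HH_\eta)$ side of the chains.

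The disks have disjoint interiors and miss $V$. So the images of $V$ under the group generated by the reflections in their boundaries are disjoint. These images meet along circular arcs in the pattern of a tree, and together with the arcs they form a simply connected domain $\Omega^+$. Let $\Gamma^+$ be the orientation preserving subgroup of the group generated by $\Gamma$ and the reflections. It acts freely on $\Omega^+$, and the quotient is the double of $V/\Gamma$ along the arcs. The product of the reflections in two tangent circles is parabolic, so the points of tangency give punctures. Hence the quotient has finite type.

Let $\pi:\HH\to\Omega^+$ be a Riemann map. Then $G^+=\pi^{-1}\Gamma^+\pi$ is a lattice. The map $\iota=\pi^{-1}\circ f$ embeds $\HH_\eta/G_0$ conformally in $\HH/\pi^{-1}\Gamma\pi$ as a homotopy equivalence. Its boundary curves are not peripheral in $\HH/G^+$, so the complementary annuli have finite modulus. Therefore $\iota|_{\HH_\eta}$ extends to an equivariant quasiconformal homeomorphism of $\HH$, and by reflection to one of $\chat$. Apply Theorem \ref{finite} to $\pi$, and precompose the resulting maps with this extension. \qed

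\begin{theorem}\label{algebraic}
For every hyperbolic Riemann surface $X$, the Bers slice $B_X$ is dense in $U(X)$ in the algebraic topology.
\end{theorem}

\pf Let $Sf\in U(X)$. If $G$ is trivial, use $f(rz)$ in the disk model. If $G$ is generated by $z\mapsto z+1$, use $f(z+i\epsilon)$. If $G$ is a lattice, use Theorem \ref{finite}. We assume none of these holds.

Fix a small disk $D\subset\HH$ centered at $z_0$. Normalize all injective maps that are conformal on $D$ to have the form $(z-z_0)^{-1}+O(z-z_0)$. By the Koebe theorem they send the complement of $D$ into a fixed disk $D'\subset\cx$. Areas and Dirichlet integrals below are Euclidean, and $C$ denotes constants independent of $\epsilon$.

Given $\epsilon>0$, choose $W$ by Lemma \ref{exhaust}. The group $G_W$ is of the second kind, and we define $\HH_\eta$ using it. Taking $W$ large and then $\eta$ small, we can arrange that
$$A=\HH-(\tilde W\cap\HH_{2\eta})$$
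misses $D$ and that $\area f(A)<\epsilon$. By Lemma \ref{cap} there is a normalized $G_W$-equivariant quasiconformal homeomorphism $w_1$, conformal on $\HH_\eta$, with $|w_1-f|<\epsilon$ on $D$ and $\area w_1(A\cap\HH_\eta)<\epsilon$.

We next modify $w_1$ to make room for the rest of the group. Each frontier geodesic of $\tilde W$, together with its mirror image, bounds a round disk $\Delta$ disjoint from $\tilde W$. In a coordinate where $\Delta=\{|\arg z|<\pi/2\}$, let $h_1$ preserve $|z|$ and act on the argument piecewise linearly by
$$[-\pi/2,\pi/2]\to[0,\pi/2],\qquad[-\pi/2-s,-\pi/2]\to[-\pi/2-s,0].$$
Here $s>0$ is so small that the sectors belonging to different disks are disjoint, and $h_1$ is the identity elsewhere. Similarly, at each interval of discontinuity of $G_W$, let $h_2$ act on the argument by $[0,2\eta]\to[\eta,2\eta]$ and $[-\eta,0]\to[-\eta,\eta]$. Both maps are quasiconformal and commute with $G_W$. Put
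$$M=w_1\circ h_2\circ h_1,\qquad A'=A\cup\bigcup\Delta .$$
On $\HH-A$ we have $M=w_1$. The map $h_2\circ h_1$ sends $A'$ into $A\cap\HH_\eta$ with dilatation at most $4$. So
\begin{equation}\label{small}
M\mbox{ is $4$-quasiconformal on }A',\qquad\area M(A')<\epsilon .
\end{equation}

Let $\mu$ be the coefficient on $Y$ that equals the coefficient of $M$ on $W^*$ and vanishes elsewhere. Put $w=w^\mu$. The maps $w$ and $M$ have the same coefficient almost everywhere outside $A'$. We will show that they are close near $z_0$.

Inside the disks $\Delta$ we have no control on the dilatation of $w$, so we replace $w$ there. Put $u(z)=w(z)-w(\bar z)$. On $\Delta\cap\HH^*$ define
$$\Phi(z)=w(\bar z)+\chi(z)u(z),$$
where $\chi$ decreases linearly from $1$ to $0$ as the hyperbolic distance from $\partial\Delta\cap\HH^*$ goes from $0$ to $d$. Elsewhere put $\Phi=w$. This map is continuous. The support of $\chi$ lies in the closure of the component $V\subset\Delta$ of $\HH^*-G\tilde W^*$ that is adjacent to $\tilde W^*$. The map $w$ is conformal on $V$ and on $\HH$, and $u$ vanishes on the real axis. Lemmas \ref{exhaust} and \ref{poincare} give
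$$\int_V|u|^2dA\le C\int_V|\nabla u|^2\le C\area w(\Delta),$$
where $dA$ is hyperbolic area. Hence $\int_\Delta|\nabla\Phi|^2\le C\area w(\Delta)$. The sets $w(\Delta)$ are disjoint and lie in $D'$, and $\Phi=w$ is conformal on $A$. Summing, we find that $\Phi$ is locally in $W^{1,2}$ away from $z_0$ and that
$$\int_{A'}|\nabla\Phi|^2\le C .$$

Now let $\Psi=\Phi\circ M^{-1}$. Then $\bar\partial\Psi=0$ almost everywhere outside $M(A')\subset D'$, and $\Psi(z)-z\to0$ at infinity. By (\ref{small}) and the Cauchy--Schwarz inequality,
$$\int_\cx|\bar\partial\Psi|\le\left(\area M(A')\right)^{1/2}\left(4\int_{A'}|\nabla\Phi|^2\right)^{1/2}\le C\sqrt\epsilon .$$
The Cauchy--Pompeiu formula gives $|\Psi(z)-z|\le C\sqrt\epsilon$ at distance at least $1$ from $D'$. So $|w-w_1|\le C\sqrt\epsilon$ on a fixed neighborhood of $z_0$. As $\epsilon\to0$ the maps $w$ converge to $f$ near $z_0$. They form a normal family on $\HH$, so they converge to $f$ there. \qed

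\section{Zippers}

In this section distances on $\chat$ are chordal, and M\"obius transformations are compared in the uniform metric. Fix a smooth embedded curve $Z:\reals\to\cx$ with $Z(t+1)=Z(t)+1$ whose tangent takes every direction. A row of $\Omega$-shaped bumps will do. Let $\bar Z=Z\cup\{\infty\}$. A path {\em $\theta$-traces} $Z$ if it lies in the $\theta$-neighborhood of $\bar Z$ and passes within $\theta$ of every point of $Z[-p,p]$. The integer $p$ is fixed by the next lemma.

\begin{lemma}\label{lock}
There are an integer $p$ and a compact neighborhood $\cU$ of the identity in $PSL_2\cx$ with the following property. For every neighborhood $\cV$ of the identity there is a $\theta>0$ such that, if $Q$ and $Q'$ are paths that $\theta$-trace $Z$, $A\in\cU$ and $Q\cap AQ'=\emptyset$, then $A\in\cV$.
\end{lemma}

\pf An infinitesimal M\"obius transformation is a polynomial vector field $v$ of degree at most $2$. If $v\ne0$, its direction at $Z(t+k)$ tends to that of its leading coefficient as $k\to\infty$. So its normal component along $Z[0,\infty)$ takes both signs. By compactness of the unit sphere of such fields, one arc $Z[0,q]$ works for all $v\neq0$. Each integer translate of this arc also works.

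Take three disjoint such translates $Z_1,Z_2,Z_3$. Take disjoint closed rectangles $O_i$, each a thin tubular neighborhood of an arc slightly longer than $Z_i$. Choose $p$ so that these arcs lie in the interior of $Z[-p,p]$. Choose $\cU$ so small that each $A\in\cU$ maps $Z_i$ into the interior of $O_i$ and, unless $A=\id$, maps two points of $Z_i$ to opposite sides of $Z$.

If the lemma fails, there are $\theta_n\to0$, paths $Q_n,Q_n'$, and $A_n\to A\ne\id$ in $\cU$, with $Q_n\cap A_nQ_n'=\emptyset$. Removing two of the rectangles disconnects a thin neighborhood of the Jordan curve $\bar Z$, and a tracing path visits both parts. So for large $n$ each path runs through at least two rectangles from end to end. We may therefore assume that both paths run through the same $O_i$.

Now $Q_n'$ has a subpath close to $Z_i$ whose ends are close to the two points that $A$ sends to opposite sides. Its image under $A_n$ lies in $O_i$, and the ends of this image stay a definite distance from $Z$ on opposite sides. So it meets the subpath of $Q_n$ that runs through $O_i$. This is a contradiction. \qed

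For small $b>0$ and an integer $N>2p$, the {\em hairpin} $\Lambda$ is the boundary of the Euclidean $b$-neighborhood of $Z[0,N]$, with the semicircle around $Z(N)$ deleted. Parametrize it by arclength. For integers $p\le k\le N-p$, let $I_k^+$ and $I_k^-$ be the parameter intervals of the two strands parallel to $Z[k-p,k+p]$.

We now describe the surgery that draws hairpins. Fix $b$, $d$ and $R>0$. Take finitely many geodesic arcs in $X$ whose lifts are pairwise at least $2d$ apart. Assume each arc $\sigma$ has length $R$ times that of some hairpin $\Lambda$, and parametrize it at speed $R$ on the same interval as $\Lambda$. The integer $N$ may vary from arc to arc. Cut $Y$ along $\sigma^*$ and cut a copy of $\chat$ along $\Lambda$. Glue the two banks over $\sigma^*(t)$ to the two banks over $\Lambda(t)$, respecting orientations.

Each inserted piece is a disk and the gluing is bi-Lipschitz. So we obtain a Riemann surface $Y'$ and a quasiconformal homeomorphism $Y\to Y'$ that is the identity outside the $d$-neighborhoods of the arcs. Let $\mu$ be its coefficient and put $f=w^\mu|_\HH$. In the next two lemmas $\tilde\sigma$ is any lift of one of the arcs, and $T(z)=z-1$.

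\begin{lemma}\label{draw}
Given $\theta$ and $d$, there are $b$ and $R$, independent of $X$ and of the arcs, for which there exist M\"obius transformations $B_k$, $p\le k\le N-p$, such that:
\begin{enumerate}
\item $B_kf(\HH)$ lies in the $\theta$-neighborhood of $\bar Z$;
\item both paths $B_kf\tilde\sigma(I_k^\pm)$ $\theta$-trace $Z$;
\item $B_{k+1}B_k^{-1}$ is within $\theta$ of $T$.
\end{enumerate}
\end{lemma}

\pf Fix a small $b<\theta/4$. The domain $w^\mu(\HH^*)$ is the universal cover of $Y'$. So it contains a conformal image $v$ of $\HH^*$ cut along the lifts of the arcs. It also contains a conformal image $F$ of $\chat-\Lambda$, attached along $\tilde\sigma^*$. The boundary values $F^\pm$ on the two banks over $\Lambda(t)$ equal those of $v$ over $\tilde\sigma^*(t)$.

For any M\"obius transformation $B$, regard $Bv(z)-Bf(\bar z)$ as a map to $\reals^3$. It tends to zero at the circle at infinity, because $v$ differs from $w^\mu$ by a map that moves points a bounded hyperbolic distance. Its Dirichlet integral is bounded by a multiple of the area of the sphere. Lemma \ref{poincare} gives
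\begin{equation}\label{tie}
\int\left|Bf\tilde\sigma(t)-BF^\pm(\Lambda(t))\right|^2dt\le C(d)/R .
\end{equation}

Fix a point $z_0\in\cx$ far above $Z$. Choose $B_k$ so that $B_kF(z+k)$ has the same $2$-jet at $z_0$ as the identity. Suppose the lemma fails for a sequence of examples with $R_n\to\infty$, at indices $k_n$. After passing to a subsequence, the translated hairpins $\Lambda_n-k_n$ are eventually constant on each compact set. Call the limit $\Lambda_\infty$. Put
$$F_n(z)=B_{k_n}F(z+k_n),\qquad H_n(z)=\frac1{F_n(z)-z_0}-\frac1{z-z_0}.$$
The functions $H_n$ are holomorphic off the hairpin and vanish at $z_0$. They are uniformly bounded, by the Koebe theorem. Their Dirichlet integrals are locally bounded, since $F_n$ is injective. By (\ref{tie}), their jumps across the hairpin tend to zero in $L^2$.

By Green's formula, any limit of the $H_n$ satisfies $\bar\partial H=0$ on all of $\cx$ in the sense of distributions. It is bounded and vanishes at $z_0$, so it is zero. Thus $F_n\to\id$ locally uniformly on $\cx-\Lambda_\infty$.

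The image of $F_n$ therefore covers any given compact subset of $\cx-\Lambda_\infty$ for large $n$. This image is disjoint from $B_{k_n}f(\HH)$, which gives 1. Convergence near $z_0+1$ gives 3. By compactness of the trace operator, the boundary values of $H_n$ tend to zero locally in $L^2$. With (\ref{tie}), this shows that $B_{k_n}f\tilde\sigma(t)$ approaches $\Lambda_n(t)-k_n$ in measure on $I_{k_n}^\pm$. Together with 1, this gives 2. So the lemma holds for large $n$, a contradiction. \qed

\begin{lemma}\label{trap}
Given $d$, there are $b$, $R$, $L$ and $\delta>0$ with the following property. For each $K$ there is an $N_0$ such that, if $N\ge N_0$ and $g$ is univalent on $\HH$ with $|Sg-Sf|_h<\delta$ on the $L$-neighborhood of $\tilde\sigma$, then $g$ has no $K$-quasiconformal extension to $\chat$.
\end{lemma}

\pf Choose a compact neighborhood $\cV$ of the identity such that $T\cV T^{-1}$ lies in the interior of $\cU$. Take $\theta$ small, in particular so small that Lemma \ref{lock} applies to $\cV$ with $2\theta$. Take $b$ and $R$ from Lemma \ref{draw}. There is an $L$, independent of $k$ and $N$, such that $\tilde\sigma(I_k^\pm\cup I_{k+1}^\pm)$ lies in a disk $D_k^\pm$ of radius $L$ centered on $\tilde\sigma$. At the turn of the hairpin we may take $D_p^+=D_p^-$.

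The map $B_kf$ omits a fixed disk, and the image of $D_k^\pm$ has diameter bounded below. After the center of $D_k^\pm$ is moved to $i$, such univalent maps lie in a compact family. Hence there is a $\delta>0$, depending only on $L$ and $\theta$, for which the hypothesis on $g$ gives M\"obius transformations $A_k^\pm$ with $A_k^\pm g$ within $\theta$ of $B_kf$ on $D_k^\pm$. We take $A_p^+=A_p^-$. The paths
$$Q_k^\pm=A_k^\pm g\tilde\sigma(I_k^\pm)$$
then $2\theta$-trace $Z$. Put $J_k=A_k^+(A_k^-)^{-1}$. Since $g$ is injective, $Q_k^+$ and $J_kQ_k^-$ are disjoint. So $J_k\in\cU$ implies $J_k\in\cV$.

Put $E^\pm=A_{k+1}^\pm(A_k^\pm)^{-1}$. On $\tilde\sigma(I_{k+1}^\pm)$, the maps $A_{k+1}^\pm g$, $B_{k+1}f$, $TB_kf$ and $TA_k^\pm g$ agree up to $O(\theta)$. The image contains three points a definite distance apart, so $E^\pm$ is within $O(\theta)$ of $T$. As $J_{k+1}=E^+J_k(E^-)^{-1}$, for small $\theta$ the condition $J_k\in\cV$ implies $J_{k+1}\in\cU$. Since $J_p=\id$, induction gives $J_k\in\cV$ for all $k$.

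Take $k=N-p$. The map $A_k^+g$ sends the two segments $\tilde\sigma(I_k^\pm)$ to sets of diameter bounded below. These segments are far apart on one geodesic, so they are separated by a round annulus in $\chat$ whose modulus tends to infinity with $N$. A $K$-quasiconformal image of this annulus has large modulus, so one of its complementary components has small diameter. For large $N$ this is impossible. \qed

\begin{theorem}\label{fails}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. If the areas of the components of the $\epsilon$-thick part of $X$ have no finite upper bound, then some point of $U(X)$ has distance at least $\delta$ from $B_\HH$.
\end{theorem}

\pf We may assume $\epsilon$ is small. Put $d=\epsilon/4$. We first find long arcs with separated lifts.

Cut $X$ along the closed geodesics of length less than $2\epsilon$. Each piece has geodesic boundary and contains at most one thick component. In the path metrics of the pieces, the thick components have no bound on their diameters, since balls of given radius have bounded area. Every thick point is a bounded distance from the part of its piece outside the half collars of the boundary and the cusp neighborhoods. So we can find two points of that part, in one piece, that are as far apart as we like. Join them by a shortest path $\sigma$ in the piece.

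The half collars and cusp neighborhoods are cut off by curves of length less than $2$, so $\sigma$ enters them to depth less than $1$. Hence $\sigma$ is a geodesic, lies in the $\epsilon$-thick part, and stays at distance more than $1$ from the cuts. If two lifts of $\sigma$ came within $2d$, minimality would give an essential loop of length at most $4d=\epsilon$ based on $\sigma$. This is impossible. Minimality also shows that $\sigma$ meets a given compact set in a parameter set of bounded diameter. So arbitrarily long subarcs avoid that set.

Take $b,R,L,\delta$ from Lemma \ref{trap}. We can now choose arcs $\sigma_1,\sigma_2,\dots$, with all lifts pairwise at least $2d$ apart, whose lengths fit hairpins with $N_j\to\infty$. Let $f_n$ come from the surgery on the first $n$ arcs. Along a subsequence, $Sf_n$ converges locally uniformly to some $\phi\in U(X)$.

Suppose $g$ has a $K$-quasiconformal extension and $\|Sg-\phi\|<\delta$. Fix $j$ with $N_j\ge N_0$ and a lift of $\sigma_j$. For large $n$ in the subsequence, $|Sg-Sf_n|_h<\delta$ on the $L$-neighborhood of this lift. This contradicts Lemma \ref{trap}. \qed

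\section{The Bers conjecture in norm}

Until the end of the proof of Theorem \ref{holds}, assume that every limit at infinity of $X$ has finite area. Fix a small $\delta>0$. Constants in $O(\cdot)$ are absolute. Choose $a\ge1$ so that $r^2e^{-2\pi r}\le\delta$ for $r\ge a$. Choose a small $t_0$ so that $\delta^2m\ge a$ whenever $\ell\le t_0$.

For $t\le t_0$, a {\em $t$-piece} is a component of the complement of the closed geodesics of length at most $t$. If $W$ is a piece of finite area, let $W^\circ$ be the compact set left after removing the points of height greater than $a$ in its cusps and boundary collars. For a side of a boundary curve that faces $W$, choose $\zeta$ so that this side is $|y|<m/2$.

We call $W$ {\em $k$-good} if it has finite area and satisfies the following condition. For each $\phi\in U(X)$ there is a coefficient $\nu$ on $W^*$ with $|\nu|\le k$, vanishing at heights at least $\delta m/4$ in the boundary collars, such that (G1) and (G2) hold for every coefficient $\mu$ on $Y$ that agrees with $\nu$ on $W^*$, except possibly at heights at least $\delta m$ in the boundary collars.
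\begin{itemize}
\item[(G1)] $|\beta(\mu)-\phi|_h\le\delta$ on $W^\circ$.
\item[(G2)] At each side facing $W$, the flat coordinate of $w^\mu$ satisfies
$$|\xi(i\delta m/2)-\xi(-i\delta m/2)-i\delta m|\le\delta^2m$$
for every choice of the origin of $\zeta$ on the line $y=0$.
\end{itemize}
No bound is placed on the dilatation of $\mu$ away from $W^*$.

\begin{lemma}\label{good}
Suppose $(X,p_n)$ converges to a limit at infinity $X_\infty$. There are $k<1$ and an integer $j$ such that, for all large $n$, the point $p_n$ lies in a $k$-good $(t_0/j)$-piece.
\end{lemma}

\pf Choose $j$ so that $t_0/j$ is less than the length of every closed geodesic of $X_\infty$. The $(t_0/j)$-piece $W_n$ containing $p_n$ converges to $X_\infty$, and its boundary lengths tend to zero. By Theorem \ref{finite} and compactness, there are finitely many compactly supported coefficients $\nu$ on the mirror of $X_\infty$ such that the points $\beta(\nu)$ are $\delta/2$-dense in $U(X_\infty)$. Carry them to $W_n^*$ by almost isometries. For large $n$ the resulting coefficients are bounded by one $k<1$.

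Suppose infinitely many $W_n$ fail to be $k$-good, and let $\phi_n$ witness this. Conjugate so that $p_n$ lifts to $i$. We may assume $\phi_n\to\phi_\infty\in U(X_\infty)$. Choose $\nu$ from our finite list with $\|\beta(\nu)-\phi_\infty\|\le\delta/2$. There are coefficients $\mu_n$ that agree with its transplant as in the definition and violate (G1) or (G2). By Lemma \ref{converge}, $w^{\mu_n}\to w^\nu$ on $\HH\cup\HH^*$. So (G1) holds for large $n$.

For (G2), follow one side of one boundary curve. Its deck transformation converges to a parabolic, and we may choose the coordinates $\zeta$ to converge to a cusp coordinate. Fix $r$ so that $\mu_n$ vanishes on $r-1<|y|<\delta m$. Normalize the limiting holonomy to be $z\mapsto z+1$. The $w^{\mu_n}$-images of the segments $\pm ir+[0,1]$ then lie in a fixed disk of $\cx$. On this disk, a branch of the coordinate that conjugates the $n$th holonomy to $z\mapsto z+1$ converges to the identity, up to an additive constant.

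Different branches differ by multiples of $2\pi i/\lambda$. So by (\ref{period}) there is an integer $q_n$ such that the $\xi$-images of $ir+[0,1]$ and $-ir+2iq_nm+[0,1]$ together have bounded diameter. In $\cx/\integers$ the annulus between these two curves has bounded modulus. If $q_n\ne0$, it would contain a conformal image of an annulus in $\HH/\langle\gamma\rangle$ of modulus at least $m-r$. Since $m\to\infty$, we have $q_n=0$ for large $n$.

Thus $\xi(ir)-\xi(-ir)$ is bounded. By part 1 of Lemma \ref{collar}, applied to the two bands $r-1<|y|<\delta m$, the left side of (G2) is bounded as well. So (G2) holds for large $n$, a contradiction. \qed

\begin{lemma}\label{decompose}
There are a $k<1$ and a family of disjoint closed geodesics of length at most $t_0$ that cut $X$ into $k$-good pieces and finitely many other pieces of finite area. Every curve of the family has a good piece on at least one side.
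\end{lemma}

\pf Use a fixed Margulis constant to define the thick part. There is an $n$ such that every thick point outside some compact set lies in a $(1-1/n)$-good $(t_0/j)$-piece with $j\le n$. Otherwise a diagonal sequence of points would contradict Lemma \ref{good}. Any two such pieces are nested or disjoint. Keep the maximal ones and cut along their boundaries. The rest of $X$ has geodesic boundary and compact thick part. So it has finitely many components, each of finite area. \qed

We call the pieces of the second kind {\em central}.

\begin{theorem}\label{holds}
If every limit at infinity of $X$ has finite area, then $B_X$ is dense in $U(X)$ in norm.
\end{theorem}

\pf Given $\phi\in U(X)$, we construct a coefficient $\mu$ on $Y$ with $\|\beta(\mu)-\phi\|=O(\delta)$. Use the decomposition of Lemma \ref{decompose}. There are three kinds of region in $Y$.

On the mirror of a good piece, up to height $\delta m$ in its boundary collars, let $\mu$ be the coefficient $\nu$ given for $\phi$.

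Next take a curve with good pieces on both sides. As $\tau$ ranges over the upper half plane, the numbers
$$\alpha_\tau=\frac{2i}{i(1+2\delta)+\tau}$$
fill the open disk with center and radius $1/(1+2\delta)$. So there is a finite set of values $\tau$, depending only on $\delta$, from which we can choose one with $\alpha_\tau=\alpha(\phi)+O(\delta)$. On the middle band $-(1-\delta)m<y<-\delta m$, let $\mu$ be the coefficient of the real linear map of the $\zeta$-plane that fixes $1$ and sends $i(1-2\delta)$ to $\tau$.

Finally take a central piece $W$, with lift $\tilde W$ and group $G_W$. By Theorem \ref{algebraic} there is an equivariant quasiconformal homeomorphism $w_1$, conformal on $\HH$, such that $|Sw_1-\phi|_h\le\delta$ on the closure of $W$, apart from the points of height greater than $a$ in its cusps. At each boundary geodesic of $\tilde W$, use the coordinate $\zeta$ of the good piece on the other side. Let $h$ fix $\operatorname{Re}\zeta$ and act on $y$ as follows. It is the identity for $|y|\ge m/4$, it is $y\mapsto y+2\delta m$ for $|y|\le\delta m$, and it is linear on the two remaining intervals.

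The map $w_1\circ h$ is $G_W$-equivariant. Its coefficient is $O(\delta)$ on $\HH$ and vanishes on the sectors $|y|<\delta m$, which $h$ translates into $\HH$. Let $\mu$ equal this coefficient on $W^*$ and on the adjoining bands $-m/2\le y\le-\delta m$.

These regions partition $Y$. Only finitely many central pieces and values of $\tau$ occur, so $\|\mu\|_\infty<1$. Put $w=w^\mu$ and $\psi=\beta(\mu)\in B_X$.

By (G1), $|\psi-\phi|_h\le\delta$ on $W^\circ$ for each good piece $W$. By Lemma \ref{collar}, $|\psi-\phi|_h=O(\delta)$ at heights at least $a$ in the cusps. The same holds at heights at least $a$ in a collar, provided
\begin{equation}\label{match}
\alpha(\psi)^2=\alpha(\phi)^2+O(\delta).
\end{equation}
It remains to prove (\ref{match}) and to estimate $\psi-\phi$ on the central pieces.

Suppose a curve has good pieces on both sides. We compute the period (\ref{period}) in four steps, starting at $y=-\delta m/2$. By (G2), crossing either of the lines $y=0$ and $y=m$, over an interval of length $\delta m$, changes $\xi$ by $i\delta m+O(\delta^2m)$. By part 1 of Lemma \ref{collar}, the rest of $\HH$ contributes $i(1-\delta)m+O(1)$. The same lemma, applied after the piecewise linear change of coordinate that straightens $\mu$, shows that the rest of $\HH^*$ contributes $i\delta m+\tau m+O(1)$. Hence
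$$\frac{2im}{\alpha(\psi)}=\frac{2\pi i}\lambda=\left(i(1+2\delta)+\tau+O(\delta^2)\right)m .$$
So $\alpha(\psi)=\alpha_\tau+O(\delta^2)$, which gives (\ref{match}).

Now let $W$ be central. Behind each boundary geodesic of $\tilde W$, alter $\xi$ on the band $|y|\le\delta m/2$. Keep its boundary values and make it affine on vertical segments. By (G2) and part 1 of Lemma \ref{collar}, the derivative of the new map differs from the identity by $O(\delta)$. So the new map is a homeomorphism onto the same image, with coefficient $O(\delta)$. This changes $w$ to a quasiconformal homeomorphism $w_2$ of $\chat$.

The coefficients of $w_2$ and $w_1\circ h$ are both $O(\delta)$ on $\HH$ and on the sectors $|y|<\delta m$. They agree almost everywhere else. So $w_2\circ(w_1\circ h)^{-1}$ has coefficient $O(\delta)$. On the $1/2$-neighborhood of $\tilde W$ we have $w_2=w$ and $w_1\circ h=w_1$. Lemma \ref{schwarz} gives $|\psi-Sw_1|_h=O(\delta)$ on the closure of $W$. This is the required estimate on the central piece. Evaluating it on a boundary geodesic and using part 2 of Lemma \ref{collar} gives (\ref{match}) for that curve.

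Thus $\|\psi-\phi\|=O(\delta)$, and $\delta$ was arbitrary. \qed

Theorems \ref{fails} and \ref{holds} together give the following criterion.

\begin{cor}\label{dichotomy}
Suppose there is an $\epsilon_0>0$ such that, for every $\epsilon>0$, only finitely many closed geodesics of $X$ that are simple have length in $[\epsilon,\epsilon_0]$. Then $B_X$ is dense in $U(X)$ in norm if and only if, for every $\epsilon>0$, the components of the $\epsilon$-thick part have bounded area. In particular, if the lengths of the closed geodesics of $X$ are bounded below, then norm density holds if and only if $X$ has finite area.
\end{cor}

\pf Necessity is Theorem \ref{fails}. For sufficiency, fix a small $\epsilon<\epsilon_0/2$. A limit at infinity has no closed geodesic of length at most $2\epsilon$. Otherwise $X$ would have infinitely many simple closed geodesics with lengths converging to a number in $(0,\epsilon_0)$. So the $\epsilon$-thick part of the limit is connected and its complement consists of cusps. Its compact connected subsets embed almost isometrically in $\epsilon/2$-thick components of $X$, so its area is finite. The limit therefore has finite area, and Theorem \ref{holds} applies.

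If the lengths of closed geodesics are bounded below, then for small $\epsilon$ the $\epsilon$-thick part of $X$ is connected. It has finite area exactly when $X$ does. \qed

\end{document}
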